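\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,xcolor,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=violet]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newmdenv[backgroundcolor=gray!20,hidealllines=true]{graybox}
\newmdenv[backgroundcolor=blue!10,hidealllines=true]{bluebox}

\newcommand{\eps}{\varepsilon}
\newcommand{\EX}{\mathbf{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\sort}{\mathtt{sort}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\otilde}{\widetilde{O}}

\title{A Short Proof of the Directed Talagrand Theorem on the Hypergrid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The robust directed Talagrand theorem bounds the distance of a Boolean function to monotonicity by a square-root measure of its violations. Khot-Minzer-Safra (FOCS 2015) proved it for the hypercube. Black-Chakrabarty-Seshadhri (STOC 2023) extended it to the hypergrid $[n]^d$, losing a factor of $\log n$, by a long argument that recolors the edges at every sorting step.

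We give a short, self-contained proof of the hypergrid theorem, and it removes the $\log n$ loss. The idea is to replace the edge coloring by $d$ Boolean functions, each monotone in one dimension, and to sort these along with the given function. Separately, we use a sorting network to reduce monotonicity testing on the hypergrid to the hypercube case, which gives a non-adaptive, one-sided tester with $\eps^{-2}\sqrt d\cdot\mathrm{polylog}(nd/\eps)$ queries.
\end{abstract}

\section{Introduction}

Monotonicity testing has been closely tied to isoperimetry for more than a decade. Let $[n]=\{1,\ldots,n\}$ with $n\ge2$, and order the hypergrid $[n]^d$ coordinatewise. A \emph{violation} of $f:[n]^d\to\{0,1\}$ is a pair $\bx\prec\by$ with $f(\bx)=1$ and $f(\by)=0$, and $f$ is \emph{monotone} if it has none. Write $\Delta(f,g)=\Pr_\bx[f(\bx)\ne g(\bx)]$ for uniform $\bx$, and let $\eps_f$ be the minimum of $\Delta(f,g)$ over monotone $g$. We call $f$ \emph{$\eps$-far} from monotone if $\eps_f\ge\eps$. A one-sided tester queries $f$, always accepts if $f$ is monotone, and rejects with probability at least $2/3$ if $f$ is $\eps$-far. It is non-adaptive if no query depends on an earlier answer.

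\paragraph{Directed isoperimetric theorems.} The analysis of such testers rests on showing that a function with large $\eps_f$ has many violations along the axes, and that these are well spread out. On the hypercube, Khot, Minzer, and Safra~\cite{KMS} (KMS) expressed this as a robust, directed form of Talagrand's inequality~\cite{Tal}. Black, Chakrabarty, and Seshadhri~\cite{BCS} (BCS) proved the corresponding theorem for hypergrids. Table~\ref{tab:bounds} lists the known bounds. Both proofs are intricate, and the BCS proof also relies on the undirected robust inequality of KMS.

\begin{center}
\emph{Does the directed Talagrand theorem have a short proof that works for every $n$?}
\end{center}

\begin{table}[ht]
\centering
\def\arraystretch{1.3}
\begin{tabular}{|l|c|c|}
\hline
 & Domain & Lower bound on the robust objective\\ \hline
Khot, Minzer, Safra~\cite{KMS} & $\{0,1\}^d$ & $\widetilde\Omega(\eps_f)$\\ \hline
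Pallavoor, Raskhodnikova, Waingarten~\cite{PRW} & $\{0,1\}^d$ & $\Omega(\eps_f)$\\ \hline
Black, Chakrabarty, Seshadhri~\cite{BCS} & $[n]^d$ & $\Omega(\eps_f/\log n)$\\ \hline
Theorem~\ref{thm:main} & $[n]^d$ & $\eps_f/10$\\ \hline
\end{tabular}
\caption{\em Robust directed Talagrand theorems. The tilde hides a logarithmic factor.}\label{tab:bounds}
\end{table}

\subsection{Main results}

We give such a proof. Two points are \emph{$i$-aligned} if they differ in coordinate $i$ alone, and an \emph{$i$-line} consists of $n$ mutually $i$-aligned points. The aligned pairs form the edge set $E$ of the \emph{fully augmented hypergrid}. A coloring $\chi:E\to\{0,1\}$ charges each violated edge to the endpoint whose value equals its color.

\begin{definition}[Colorful Thresholded Influence~\cite{BCS}]
Put $\Phi_{f,\chi}(\bx;i)=1$ if $\bx$ is an endpoint of an $i$-aligned violation $e$ with $\chi(e)=f(\bx)$, and put $\Phi_{f,\chi}(\bx;i)=0$ otherwise. Let $\Phi_{f,\chi}(\bx)=\sum_{i=1}^d\Phi_{f,\chi}(\bx;i)$.
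\end{definition}

\begin{graybox}
\begin{theorem}\label{thm:main}
For every $f:[n]^d\to\{0,1\}$ and every coloring $\chi:E\to\{0,1\}$,
\[
\EX_{\bx\in[n]^d}\left[\sqrt{\Phi_{f,\chi}(\bx)}\right]\ \ge\ \frac{\eps_f}{10}.
\]
\end{theorem}
\end{graybox}

This is the main theorem of BCS (Theorem 1.4 in~\cite{BCS}), with $\eps_f/10$ in place of $\Omega(\eps_f/\log n)$. The indicator of $\bx_1\le n/2$ shows that it is tight up to the constant. The proof occupies Sections~\ref{sec:prelims}--\ref{sec:trackers} and uses no outside result, not even the hypercube case.

\paragraph{Monotonicity testing.} BCS derive an $O(\eps^{-2}n\sqrt d\log^5(nd))$-query tester from their theorem. That derivation uses only the statement, so Theorem~\ref{thm:main} can be substituted into it. In Section~\ref{sec:tester}, which is not needed for Theorem~\ref{thm:main}, we take a different route that avoids the factor $n$.

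\begin{graybox}
\begin{theorem}\label{thm:tester}
Monotonicity of $f:[n]^d\to\{0,1\}$ can be tested non-adaptively, with one-sided error, using $\eps^{-2}\sqrt d\cdot\mathrm{polylog}(nd/\eps)$ queries.
\end{theorem}
\end{graybox}

This second result does use the KMS hypercube tester as a black box, and we do not track the power of the logarithm.

\subsection{Challenges}

The natural way to make $f$ monotone is to sort it, one dimension at a time. BCS follow this process through \emph{tracker functions} $g_\bx(A)$, which give the value at $\bx$ after the dimensions in $A$ have been sorted. Their main task is to bound the undirected Talagrand objective of the trackers by the directed objective of $f$. Two things make this hard.

\medskip\noindent
{\bf Challenge \#1, sorting does not act on colorings.} A sort moves the violations, so the colors have to be reassigned. BCS construct hypergrid colorings for all sets of sorted dimensions and a hypercube coloring for each tracker. They relate these by a hybrid argument, with a case analysis at each step.

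\medskip\noindent
{\bf Challenge \#2, the recoloring needs structure.} That analysis applies when both halves of every line are already sorted. Reducing to this case takes another recoloring argument and $\log n$ scales, which is the source of the loss.

\subsection{Main Ideas}

We discard the coloring at the outset. The points charged in dimension $i$ cover all $i$-aligned violations. So, by changing $f$ only at those points, we get a function $h_i$ that is monotone in dimension $i$. We call $h_i$ a \emph{repair}. It then suffices to bound $\eps_f$ by the expected square root of the number of repairs that disagree with $f$ at a random point.

Unlike colorings, repairs can be sorted, and two facts do the work of the hybrid argument.
\begin{itemize}
\item Sorting $f$ and all the repairs together does not increase the expected square root of the number of disagreements. This holds for arbitrary Boolean functions.
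\item Sorting in dimension $i$ has no effect on $h_i$, even after other sorts. So the tracker of $h_i$ does not depend on its $i$th variable.
\end{itemize}
Thus the tracker of $f$ is close, for each $i$, to a function that ignores variable $i$. This is exactly the hypothesis of the undirected robust Talagrand inequality, which we prove by a short induction. It follows that sorting a random half of the dimensions gives nearly the same function as sorting the other half. A telescoping sum finishes the proof.

\subsection{Related Work}

Monotonicity testing goes back to~\cite{GGLRS,DGLRRS}, and its link with directed isoperimetry to Chakrabarty and Seshadhri~\cite{CS16}. The closest work to ours is~\cite{BCS}, which contains the only earlier proof of the robust hypergrid theorem that we know. Braverman, Khot, Kindler, and Minzer~\cite{BKKM} independently proved an uncolored version by embedding into a hypercube, losing $n^3$ and logarithmic factors. Eldan, Kindler, Lifshitz, and Minzer~\cite{EKLM} simplified the undirected theory. Other approaches to directed inequalities include the heat process of Ferreira Pinto~\cite{Fer} and the routing conjectures of~\cite{CS25}.

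Several parts of our proof are borrowed. The sort operator and Claim~\ref{clm:sort} are from~\cite{DGLRRS}, and the relation between vertex covers and monotone corrections is standard~\cite{FLNRRS}. The trackers are from BCS, who modeled them on the split operator of KMS. The principle behind Lemma~\ref{lem:contract}, that sorting concentrates counts and so lowers a sum of square roots, is the majorization idea of BCS. Lemma~\ref{lem:undirected} is a form of the undirected robust inequality of KMS, and we prove it with Bobkov's induction~\cite{Bob,BG}. The telescoping argument is due to~\cite{KMS,PRW}, and we use the random-order version from BCS. What is new is the use of repairs and of their trackers, which eliminates recoloring, hybrids, and semisorting.

For testing, the best earlier bounds that we know are $\otilde(\eps^{-2}n\sqrt d)$~\cite{BCS} and $\eps^{-2}d^{1/2+o(1)}$~\cite{BCSb}. Non-adaptive testers need $\widetilde\Omega(\sqrt d)$ queries already on the hypercube~\cite{CWX}. The sorting network in Section~\ref{sec:tester} is Batcher's~\cite{Bat}; we have not seen it used for this purpose.

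\section{Preliminaries}\label{sec:prelims}

A function is \emph{$i$-monotone} if it is nondecreasing on every $i$-line. A function that is $i$-monotone for all $i$ is monotone.

\begin{definition}
The operator $\sort_i$ rearranges the values on each $i$-line into nondecreasing order. For a list $A$ of distinct dimensions, $A\circ f$ is the result of applying $\sort_i$ to $f$ for each $i$ in $A$, in the listed order. In $A\circ B\circ f$, the list $B$ is applied first.
\end{definition}

\begin{claim}\label{clm:sort}
Let $A$ be a list of dimensions.
\begin{enumerate}
\item[(a)] $A\circ f$ is $j$-monotone for every $j\in A$. In particular, $A\circ A\circ f=A\circ f$.
\item[(b)] If $h$ is $j$-monotone, then deleting $j$ from $A$ does not change $A\circ h$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $i\ne j$. In a $j$-monotone function, the restrictions to two $i$-lines that differ only in coordinate $j$ are ordered pointwise. The lower one has no more ones than the upper one, so they remain ordered after sorting. Hence $\sort_i$ preserves $j$-monotonicity. Both parts follow, because $\sort_j$ makes every function $j$-monotone and fixes those that already are.
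\end{proof}

\subsection{Sorting and the Talagrand Objective}

\begin{definition}
For Boolean functions $f$ and $(h_i)_{i\in S}$ on $[n]^d$, let
\[
T\big(f,(h_i)_{i\in S}\big)=\EX_\bx\sqrt{\,|\{i\in S: f(\bx)\ne h_i(\bx)\}|\,}.
\]
\end{definition}

\begin{bluebox}
\begin{lemma}[Contraction]\label{lem:contract}
For all Boolean functions $f$, $(h_i)_{i\in S}$ and every list $A$,
\[
T\big(A\circ f,(A\circ h_i)_{i\in S}\big)\le T\big(f,(h_i)_{i\in S}\big).
\]
In particular, taking $|S|=1$, we have $\Delta(A\circ f,A\circ h)\le\Delta(f,h)$.
\end{lemma}
\end{bluebox}

\begin{proof}
It is enough to treat one sort on one line. Let $a,b_1,\ldots,b_k:[n]\to\{0,1\}$ be the restrictions of $f$ and the $h_i$ to that line. Write $a^*$ for the sorted version of $a$, and $|a|$ for its number of ones.

The weights $w_i=\sqrt i-\sqrt{i-1}$ are decreasing. So $\sum_{i\in I}w_i\le\sqrt{|I|}$ for every $I\subseteq[k]$, with equality if $I$ is an initial segment. Relabel so that $|b_1|\le\cdots\le|b_k|$. Then $b_1^*\le\cdots\le b_k^*$, so every set $\{i:b_i^*(c)=0\}$ is an initial segment. Therefore
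\begin{align*}
\sum_{c:\,a^*(c)=1}\sqrt{|\{i:b_i^*(c)=0\}|}
&=\sum_i w_i\max(|a|-|b_i|,0)\\
&\le\sum_i w_i\,|\{c:a(c)=1,\ b_i(c)=0\}|
\ \le\sum_{c:\,a(c)=1}\sqrt{|\{i:b_i(c)=0\}|}.
\end{align*}
The same argument, with the $b_i$ relabeled by their number of zeros, gives this inequality with the values $0$ and $1$ exchanged. Adding the two inequalities proves the lemma.
\end{proof}

\subsection{The Undirected Inequality}

We need the next lemma only for Boolean functions, for which $U(g)=0$. Allowing real values makes the induction work.

\begin{bluebox}
\begin{lemma}\label{lem:undirected}
Let $U(t)=\sqrt2\,t(1-t)$. Suppose $g,g_1,\ldots,g_k:\{0,1\}^k\to[0,1]$, and $g_i$ does not depend on the $i$th variable. Then, under the uniform measure,
\[
U(\EX g)\le\EX\sqrt{U(g)^2+\textstyle\sum_{i=1}^k(g-g_i)^2}.
\]
\end{lemma}
\end{bluebox}

\begin{proof}
We induct on $k$; the case $k=0$ is an equality. Let a bar denote the average over the last variable. Fix the other variables, and write the two values of $g$ as $t\pm s$, where $t=\bar g$ and $s\ge0$. Since $g_k$ takes the same value at both points, $\overline{|g-g_k|}\ge s$. Also $\overline{U(g)}=U(t)-\sqrt2s^2$, so
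\[
\overline{U(g)}^{\,2}+\overline{|g-g_k|}^{\,2}\ \ge\ U(t)^2+s^2\big(1-4t(1-t)\big)\ \ge\ U(\bar g)^2.
\]
Apply convexity of the Euclidean norm to the vector $(U(g),|g-g_k|,g-g_1,\ldots,g-g_{k-1})$. Together with the last display, this gives
\[
\overline{\sqrt{U(g)^2+\textstyle\sum_{i\le k}(g-g_i)^2}}\ \ge\ \sqrt{U(\bar g)^2+\textstyle\sum_{i<k}(\bar g-\bar g_i)^2}.
\]
Each $\bar g_i$ still ignores the $i$th variable. Average over the first $k-1$ variables and use the induction hypothesis.
\end{proof}

\section{Repairs and the Removal of Colorings}\label{sec:repairs}

We deduce Theorem~\ref{thm:main} from the following statement, whose proof is in Section~\ref{sec:telescope}.

\begin{graybox}
\begin{theorem}\label{thm:repairs}
Let $f,h_1,\ldots,h_d:[n]^d\to\{0,1\}$, where each $h_i$ is $i$-monotone. Then
\[
\eps_f\le10\cdot T\big(f,(h_i)_{i\in[d]}\big).
\]
\end{theorem}
\end{graybox}

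\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Let $C_i=\{\bx:\Phi_{f,\chi}(\bx;i)=1\}$. Every $i$-aligned violation has an endpoint in $C_i$, namely the one whose value equals its color. Define $h_i(\by)=1$ if and only if some $\bx\preceq\by$ on the $i$-line through $\by$ has $f(\bx)=1$ and $\bx\notin C_i$. This function is $i$-monotone.

Suppose $\by\notin C_i$. If $f(\by)=1$, then $h_i(\by)=1$, by taking $\bx=\by$. If $f(\by)=0$, then $h_i(\by)=0$, since otherwise some $i$-aligned violation would avoid $C_i$. So $h_i$ differs from $f$ only on $C_i$. Hence $T(f,(h_i)_{i\in[d]})\le\EX_\bx\sqrt{\Phi_{f,\chi}(\bx)}$, and Theorem~\ref{thm:repairs} applies.
\end{proof}

\section{Bounding the Distance to Monotonicity: Proof of Theorem~\ref{thm:repairs}}\label{sec:telescope}

Fix $f,h_1,\ldots,h_d$ as in the theorem, and abbreviate $T_S=T(f,(h_i)_{i\in S})$. A \emph{random split} of a list $S$ sends each entry to $A$ or to $B$ by an independent fair coin. Both sublists keep the order of $S$. The following lemma is proved in Section~\ref{sec:trackers}.

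\begin{bluebox}
\begin{lemma}[The two halves agree]\label{lem:halves}
If $(A,B)$ is a random split of a fixed list $S$, then
\[
\EX\,\Delta(A\circ f,B\circ f)\le2\sqrt2\,T_S.
\]
\end{lemma}
\end{bluebox}

\begin{proof}[\bf Proof of Theorem~\ref{thm:repairs}]
Let $\cD_p$ be the distribution on lists that keeps each dimension independently with probability $p$, and orders the kept dimensions uniformly at random. Put
\[
\delta(p)=\EX_{S\sim\cD_p}\,\Delta(f,S\circ f).
\]
Then $\delta(1)\ge\eps_f$ by Claim~\ref{clm:sort}(a), and $\delta(p)\le\Pr[S\ne\emptyset]\le pd$.

Draw $S\sim\cD_p$ and a random split $(A,B)$ of $S$. The list $A$ has law $\cD_{p/2}$. The list ``$B$ followed by $A$'' has law $\cD_p$: it has the same elements as $S$ and, given this set, its order is uniform by symmetry. By the triangle inequality, Claim~\ref{clm:sort}(a), and Lemma~\ref{lem:contract},
\begin{align*}
\Delta(f,A\circ B\circ f)&\le\Delta(f,A\circ f)+\Delta(A\circ A\circ f,\,A\circ B\circ f)\\
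&\le\Delta(f,A\circ f)+\Delta(A\circ f,B\circ f).
\end{align*}
Jensen's inequality, applied at each point $\bx$, gives $\EX\,T_S\le\sqrt p\,T_{[d]}$. Taking expectations above and using Lemma~\ref{lem:halves}, we get
\[
\delta(p)\le\delta(p/2)+2\sqrt{2p}\;T_{[d]}.
\]
Sum this over $p=1,\frac12,\frac14,\ldots$. Since $\delta(p)\to0$ as $p\to0$,
\[
\eps_f\le\delta(1)\le\frac{2\sqrt2}{1-2^{-1/2}}\,T_{[d]}=(4+4\sqrt2)\,T_{[d]}\le10\,T_{[d]}.\qedhere
\]
\end{proof}

\section{Tracking the Repairs: Proof of Lemma~\ref{lem:halves}}\label{sec:trackers}

\begin{proof}
Identify the sublists of $S$ with the points of $\{0,1\}^S$, so that $A$ and $B$ are each uniform on this cube. For $\bx\in[n]^d$ and $i\in S$, define the trackers
\[
g_\bx(A)=(A\circ f)(\bx),\qquad g_{\bx,i}(A)=(A\circ h_i)(\bx).
\]
By Claim~\ref{clm:sort}(b), $g_{\bx,i}$ does not depend on the $i$th variable.

Let $\mu=\EX_A\,g_\bx(A)$. If $g_\bx(A)\ne g_\bx(B)$, then one of the two equals the less likely value of $g_\bx$. This has probability at most $2\min(\mu,1-\mu)\le4\mu(1-\mu)=2\sqrt2\,U(\mu)$. So Lemma~\ref{lem:undirected} gives
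\[
\Pr[g_\bx(A)\ne g_\bx(B)]\le2\sqrt2\;\EX_A\sqrt{|\{i\in S:g_\bx(A)\ne g_{\bx,i}(A)\}|}.
\]
Average over $\bx$, and then apply Lemma~\ref{lem:contract} for each fixed $A$:
\[
\EX\,\Delta(A\circ f,B\circ f)\le2\sqrt2\;\EX_A\,T\big(A\circ f,(A\circ h_i)_{i\in S}\big)\le2\sqrt2\,T_S.\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{A Tester from a Sorting Network: Proof of Theorem~\ref{thm:tester}}\label{sec:tester}

We show that a suitable random subcube of $[n]^d$ retains an $\Omega(1/\log^2n)$ fraction of the distance to monotonicity. We then run the hypercube tester on that subcube.

\begin{theorem}[The path tester of~\cite{KMS}]\label{thm:kms}
There is a constant $C$ and, for each $m\ge1$, a distribution on pairs $\bx\preceq\by$ in $\{0,1\}^m$ such that every non-monotone $g:\{0,1\}^m\to\{0,1\}$ satisfies
\[
\Pr[g(\bx)>g(\by)]\ge\frac{\eps_g^2}{C\sqrt m\,\log^C(2m/\eps_g)}.
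\]
\end{theorem}

\subsection{Layers and their invariants}

A \emph{word} is a map $w:[n]\to\{0,1\}$. It \emph{obeys} a set $R$ of pairs $a<b$ if $w(a)\le w(b)$ for all $(a,b)\in R$. A \emph{layer} is a set of disjoint pairs $a<b$. Applying it to $w$ sorts the two values on each of its pairs. We need a sorting network whose progress can be described by such sets $R$, and Batcher's merge exchange~\cite{Bat} is one. Put $k=\lceil\log_2n\rceil$ and $L=k(k+1)$.

\begin{lemma}\label{lem:network}
There are layers $M_1,\ldots,M_L$ and sets of pairs $R_0=\emptyset,R_1,\ldots,R_L$ such that $M_t$ takes words obeying $R_{t-1}$ to words obeying $R_t$, and every word obeying $R_L$ is monotone.
\end{lemma}

\begin{proof}
Extend words to $\mathbb Z$, by zeros on the left and ones on the right. A pair with an endpoint outside $[n]$ is then always obeyed and never swapped, so we may use such pairs and delete them afterwards. Call $w$ \emph{$s$-sorted} if $w(a)\le w(a+s)$ for all $a$. Every word is $2^k$-sorted. It therefore suffices to pass from $2s$-sorted to $s$-sorted words in $k+1$ layers, for $s=2^{k-1},\ldots,2,1$.

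Treat all residues $0\le r<s$ in parallel, and write $u_j=w(r+2js)$ and $v_j=w(r+(2j+1)s)$. Let $R(q)$ be the set of constraints saying that $u$ and $v$ are nondecreasing and that $u_j\le v_j\le u_{j+q}$ for all $j$. The first layer sorts the pairs $(u_j,v_j)$. The result obeys $R(2^k)$, because minima and maxima of nondecreasing sequences are nondecreasing, and $v_j\le u_{j+2^k}$ holds for every word.

For $q=2^{k-1},\ldots,2,1$, the next layer sorts the pairs $(v_j,u_{j+q})$. It produces the nondecreasing sequences
\[
u'_j=\max(v_{j-q},u_j),\qquad v'_j=\min(v_j,u_{j+q}),
\]
with $v'_j\le u'_{j+q}$. If the input obeys $R(2q)$, then each term of the maximum is at most each term of the minimum, so $u'_j\le v'_j$. Thus the output obeys $R(q)$. Finally, a word obeying $R(1)$ is $s$-sorted.
\end{proof}

\subsection{Random subcubes}

The layer $M_t$ partitions $[n]$ into pairs and leftover singletons. Products of these blocks partition $[n]^d$ into hypercubes of dimension at most $d$. Let $Q_t(\bx)$ be the one that contains $\bx$.

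\begin{bluebox}
\begin{lemma}\label{lem:subcube}
Let $t\in[L]$ and $\bx\in[n]^d$ be independent and uniform, and let $Z$ be the distance to monotonicity of the restriction of $f$ to $Q_t(\bx)$. Then $\EX Z\ge\eps_f/(2L)$.
\end{lemma}
\end{bluebox}

\begin{proof}
Let $\sigma_t$ be the operator that applies $M_t$ on all $1$-lines, then on all $2$-lines, and so on. It does not increase $\Delta$, by Lemma~\ref{lem:contract} for lines with two points.

Applying a layer preserves the pointwise order between words. So, for $j\ne i$ and any $R$, applying it on all $i$-lines preserves the property that all $j$-lines obey $R$. Now suppose that all lines of a function obey $R_{t-1}$, and apply $\sigma_t$. The $j$-lines obey $R_{t-1}$ until their turn comes, and they obey $R_t$ from then on. By induction, $\sigma_L\cdots\sigma_1f$ is monotone. Hence
\[
\eps_f\le\sum_{t=1}^L\Delta(\sigma_L\cdots\sigma_{t+1}f,\ \sigma_L\cdots\sigma_{t+1}\sigma_tf)\le\sum_{t=1}^L\Delta(f,\sigma_tf).
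\]
Let $f_t$ agree, on each cube $Q_t(\bx)$, with a monotone function closest to $f$ on that cube. Then $\sigma_tf_t=f_t$, so
\[
\Delta(f,\sigma_tf)\le\Delta(f,f_t)+\Delta(\sigma_tf_t,\sigma_tf)\le2\Delta(f,f_t)=2\,\EX[Z\mid t].
\]
Summing over $t$ gives the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:tester}]
In one trial, choose $t$ and $\bx$ uniformly, draw a pair in $Q_t(\bx)$ from the distribution of Theorem~\ref{thm:kms}, and reject if it is a violation. If the cube is a single point, do nothing. Monotone functions are never rejected.

Suppose $f$ is $\eps$-far, and put $\eta=\eps/(4L)$. By Lemma~\ref{lem:subcube}, $\EX Z\ge2\eta$. So $\EX[Z\mathbf 1_{Z\ge\eta}]\ge\eta$, and by Jensen's inequality $\EX[Z^2\mathbf 1_{Z\ge\eta}]\ge\eta^2$. A trial therefore rejects with probability at least
\[
\rho=\frac{\eta^2}{C\sqrt d\,\log^C(2d/\eta)}.
\]
Since $L=O(\log^2n)$, running $\lceil2/\rho\rceil$ independent trials proves the theorem.
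\end{proof}

\end{document}
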